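\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Kan}{\mathbb{K}^{an}}
\newcommand{\LK}{L_{K(1)}}
\newcommand{\Ai}{A_{\mathrm{inf}}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\overline{P}}
\newcommand{\ku}{\mathsf{ku}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
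\newcommand{\hotimes}{\mathbin{\widehat{\otimes}}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\id}{\mathsf{id}}
\DeclareMathOperator{\ev}{\mathsf{ev}}
\DeclareMathOperator{\can}{\mathsf{can}}

\title{$p$-adic periods of DG categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction.}

Let $K$ be a complete discretely valued field of characteristic $0$,
with ring of integers $\Oo$ and perfect residue field $k$ of
characteristic $p$. Let $C$ be its completed algebraic closure, and
$G$ its absolute Galois group. A smooth proper variety over $K$ has de
Rham cohomology and $p$-adic \'etale cohomology. Fontaine's de Rham
conjecture, now a theorem with many proofs, says that the two become
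isomorphic over the period field $B_{dR}$.

A smooth and proper DG algebra $A$ over $K$ has the first of these
theories: it is periodic cyclic homology $HP_*(A)$ with its Hodge
filtration. The second one is more elusive. Over the complex numbers,
its role should be played by topological $K$-theory, and this is the
lattice conjecture (\cite{kkp}, \cite{ka-icm}, \cite{bl}). Over $K$, one
expects some form of $K(1)$-local $K$-theory. But nothing in the
definition of $K$-theory suggests that the result should be of finite
rank.

The co-periodic cyclic homology of Kaledin \cite{ka-co} was modelled on
the version of derived de Rham cohomology that appears in the work of
Beilinson and Bhatt on Fontaine's conjectures. It was later identified
with topological Hochschild homology with the B\"okstedt element
inverted (\cite{ka-tr}, see also \cite{mao}). In this form it makes
sense over $\Oo_C$, and it is a natural source of periods. However, it
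needs an algebra over $\Oo$ as an input. For categories that are smooth
and proper over $\Oo$, Matsumoto (\cite{ma1}, \cite{ma2}), motivated by
Petrov and Vologodsky \cite{pv}, has extracted Galois representations
from topological Hochschild homology. He identifies them with
$K(1)$-local $K$-theory on the assumption that the latter satisfies the
K\"unneth formula.

An algebra that is only given over $K$ presents two further
difficulties. There is no semistable reduction, there are no
alterations, and it is not even obvious that $A$ has a proper model.
Moreover, the usual comparison of $K$-theory with cyclic homology is a
statement about connective algebras, and $A$ is not connective and has
no affine open cover.

\medskip

The present paper develops the theory with no assumption on the
reduction, for every prime $p$. We show that $A$ always has what we call
an {\em admissible model} $\A$ over $\Oo$, and that the spectrum
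$$
\Kan(A) = \LK \lim_n \K(\A \otimes_\Oo \Oo_C/p^n)
$$
does not depend on the model. Here $\K$ is algebraic $K$-theory. We call
$\Kan(A)$ the {\em analytic $K$-theory} of $A$, since it is the
$K(1)$-local form of the continuous $K$-theory used in rigid geometry
\cite{kst}. For the derived category of a smooth proper variety, it is
$p$-completed topological $K$-theory. Our results are as follows.
\begin{itemize}
\item For every smooth and proper DG algebra $A$ over $K$, the groups
  $\Kan_i(A)$ are finitely generated $\Z_p$-modules, and $\Kan$
  satisfies the K\"unneth formula and duality.
\item There is a functorial $G$-equivariant filtered isomorphism
$$
\Kan_i(A) \otimes_{\Z_p} B_{dR} \cong HP_i(A) \otimes_K B_{dR}.
$$
  Thus $\Kan_i(A)[1/p]$ is a de Rham representation, hence a potentially
  semistable one.
\item If $A$ has good reduction, then this representation is
  crystalline, and its Dieudonn\'e module is $TP_i$ of the special
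  fibre with $p$ inverted.
\end{itemize}
These are Theorem~\ref{main.thm} and Theorem~\ref{cris.thm}. The first
two items are a $p$-adic analytic lattice conjecture and a
non-commutative de Rham conjecture. They have a consequence in which $p$
does not appear, Corollary~\ref{int.corr}.
\begin{itemize}
\item Over any field of characteristic $0$, an endofunctor of a smooth
  and proper DG category acts on each of $HP_0$ and $HP_1$ with
  characteristic polynomial in $\Z[T]$.
\end{itemize}
We stress that the completion in the definition of $\Kan$ is essential
for our method. We do not prove the corresponding statements for
uncompleted $K$-theory, nor the lattice conjecture over $\mathbb{C}$.
Subsection~\ref{alg.subs} explains what remains.

\medskip

Here is the plan. Section~\ref{mod.sec} constructs admissible models.
Section~\ref{conn.sec} is the main step: we show that after finitely
many suspensions, an admissible model becomes connective up to bounded
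torsion. The idea of gaining connectivity by iterated Calkin quotients
is due to Levy and Sosnilo \cite{ls}. They use a weight structure with
boundedness properties that a singular model need not have, and we
replace it with an approximate one, in which the attaching maps of the
cells are divisible by a fixed power of $p$. In Section~\ref{mot.sec},
we deduce that modulo motives of $\Oo/p^n$-algebras, the motive of an
admissible model is dualizable and is a retract of a shifted connective
one. The first property gives finiteness, and the second gives access to
$K$-theory and a Frobenius map. Section~\ref{per.sec} constructs the
period isomorphism. We obtain it first at the point $p=0$ of
$\operatorname{Spec}\Ai$, then spread it to nearby points, and then move
it to the de Rham point by Frobenius. Section~\ref{dg.sec} collects the
results.

Several other ideas are borrowed. Proving comparison theorems by
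$K$-theory and duality goes back to Nizio\l{} \cite{ni}, and we use
duality in the form given in \cite{amn}. The finiteness argument is of
Cartan--Serre type, as in Scholze's treatment of rigid varieties
\cite{sch}. Efimov and Scholze have introduced a refined version of
$TC^-$ in order to attach invariants of prismatic type to generic
fibres (\cite{ef}, \cite{mw}). Approximating torsion motives by
$\Oo/p^n$-linear ones and exploiting trace-class maps both come from
that circle of ideas, although we use none of its results.

\section{Models.}\label{mod.sec}

\subsection{Isogenies.}

Complexes are graded homologically, and modules are right modules unless
stated otherwise. Tensor products and $\Hom$'s are derived, and $\otimes$
is over $\Oo$ by default. For a DG algebra $\B$ over $\Oo$, we write
$\B^e=\B^{op} \otimes \B$, and we call $\B[1/p]$ its {\em generic fibre}.
We say that $\B$ is {\em proper} if it is a perfect complex of
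$\Oo$-modules. In this section, DG algebras over $\Oo$ are termwise free.

The {\em isogeny category} of an $\Oo$-linear triangulated category has
the same objects, and morphisms $\Hom(-,-)[1/p]$. Objects are {\em
isogenous} if they become isomorphic there. The isogeny category of
$\Perf(\B)$ is a dense full subcategory in $\Perf(\B[1/p])$. By
\cite{th2}, it contains every object whose class in $K_0$ vanishes.

A subcomplex $M \subset \B[1/p]$ is a {\em lattice} if $p^a\B \subset M
\subset p^{-a}\B$ for some $a \geq 0$.

\begin{lemma}\label{latt.le}
Let $\B$ be a DG algebra over $\Oo$.
\begin{enumerate}
\item There is an acyclic subcomplex $J \subset \B$ with $\B/J \cong
  H_*(\B)$.
\item For any lattice $M$ and $l \gg 0$, the sum $\Oo + p^lM$ is a DG
  subalgebra in $\B$, and $p^lM$ is an ideal in it.
\item If a power of $p$ kills $H_*(\B)$, then for some $n$ there is a map
  $\Oo/p^n \to \B$ in the homotopy category of DG algebras over $\Oo$.
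\end{enumerate}
\end{lemma}

\begin{proof}
Since boundaries form a free module, the cycles have a graded
complement. Its sum with the boundaries is the required $J$. In (ii), any
$l \geq 3a$ works. In (iii), $J$ is a lattice, so that $\Oo + p^lJ$ is a
subalgebra quasiisomorphic to $\Oo/(\Oo \cap p^lJ)$, and this is a
quotient of some $\Oo/p^n$.
\end{proof}

\subsection{Proper models.}

\begin{prop}\label{proper.prop}
Up to derived Morita equivalence, every smooth and proper DG algebra $A$
over $K$ is the generic fibre of a proper DG algebra over $\Oo$.
\end{prop}

\begin{proof}
Assume that $A \neq 0$. By \cite[Proposition 2.2, Corollary 2.13]{tv}, we
may assume that there are maps $i:A \to F$, $r:F \to A$ with $r \circ i
\simeq \id$, where $F=K\langle x_1,\dots,x_q\rangle$ is a free algebra
with $dx_j \in K\langle x_1,\dots,x_{j-1}\rangle$. Since $F$ is
cofibrant, $i \circ r$ is represented by an endomorphism $\epsilon$ of
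$F$, and the $F$-module $r^*A$ is represented by a finite-dimensional DG
module $V$. Let $B=\End_F(V)$. The functors $r^*$ and $i^*$ give maps $A
\to B \to A$ whose composition is the identity. The other composition
$f:B \to B$ is induced by $\epsilon^*$ and the natural isomorphism $g:V
\cong \epsilon^*V$. It acts on $H_*(B)$ by an idempotent $e$, and the
homotopy colimit of its iterates is $A$.

We first realize $f$ over $\Oo$. Choose a graded lattice $V_0 \subset V$.
Multiplying $x_1,\dots,x_q$ in turn by powers of $p$, we obtain a DG
algebra $F_0=\Oo\langle x_1,\dots,x_q\rangle$ that preserves $V_0$.
Repeating this, we obtain $F_1 \subset F_0 \cap \epsilon^{-1}(F_0)$ of
the same form. Both algebras are smooth over $\Oo$. Therefore $\Hom$'s
between their modules that are perfect over $\Oo$ are perfect, and they
commute with inverting $p$. After multiplying $g$ by a power of $p$, we
may then assume that it is a map $V_0 \to \epsilon^*V_0$ in $\D(F_1)$.
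Let $\B=\End_{F_0}(V_0)$. Let $\B'$ be the endomorphism algebra of the
object $(V_0,V_0,g)$ in the comma category of the two restriction
functors $\D(F_0) \to \D(F_1)$. As a complex, $\B'$ is the fibre of a map
$\B \oplus \B \to \Hom_{F_1}(V_0,\epsilon^*V_0)$, so that $\B$ and $\B'$
are proper. After cofibrant replacement, the two projections give maps
$b,a:\B' \to \B$. Over $K$, the map $a$ is a quasiisomorphism, and $b
\circ a^{-1}=f$.

Next we shrink $\B$ and $\B'$ so that $a$ becomes a quasiisomorphism.
Choose an $e$-stable graded lattice $L \subset H_*(B)$. Lift $H_*(B)$ to
spaces of cycles in $\B[1/p]$ and $\B'[1/p]$, in such a way that the unit
class lifts to $1$. Let $J$ and $J'$ be as in Lemma~\ref{latt.le}. For $c
\gg 0$, both $a$ and $b$ send the lattice $M'=L \oplus p^cJ'$ into the
lattice $M=L \oplus p^{-c}J$. Thus for $l \gg 0$ they give maps of DG
algebras
$$
a,b:\Oo+p^lM' \to \Oo+p^lM.
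$$
Both algebras have homology $\Oo+p^lL \subset H_*(B)$, on which $a$ acts
by $\id$ and $b$ acts by $e$. The homotopy colimit of the iterates of $b
\circ a^{-1}$ is therefore proper, and its generic fibre is $A$.
\end{proof}

\subsection{Admissible models.}

\begin{defn}
A DG algebra $\A$ over $\Oo$ is {\em admissible} if it is proper, and for
some $a$, the endomorphism $p^a$ of the diagonal bimodule $\A \in
\D(\A^e)$ factors through a perfect bimodule. It is an {\em admissible
model} of $A$ if in addition, $\A[1/p]$ is derived Morita equivalent to
$A$.
\end{defn}

Admissible algebras are closed under tensor products and passing to
opposites, and they include smooth and proper algebras over $\Oo$.

\begin{lemma}\label{scal.le}
Let $Q$ be a DG module without $p$-torsion over a DG algebra $\B$. Assume
that $p^a=dh+hd$ for an $\Oo$-linear map $h:Q \to Q$, and that every
element of $\B$ acts on $Q/p^a$ as a scalar. Then $p^a\id_Q=0$ in
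$\D(\B)$.
\end{lemma}

\begin{proof}
Choose a semifree resolution $Q' \to Q$ with a well-ordered basis
$\{v\}$, so that $dv=\sum_{w<v}w\,b_{wv}$. For $f \in \Hom_\B(Q',Q)$,
define $\wt{h}(f)$ by $\wt{h}(f)(v)=h(f(v))$. Then
$$
(d\wt{h}+\wt{h}d)(f)(v) = p^af(v) \pm
\sum_{w<v}\bigl(h(f(w))b_{wv}-h(f(w)b_{wv})\bigr).
$$
By assumption, the sum is divisible by $p^a$. Thus
$d\wt{h}+\wt{h}d=p^a(\id+\theta)$ with $\theta$ strictly triangular. The
map $\id+\theta$ is bijective, and it commutes with $d$ since there is no
$p$-torsion. Hence $p^a$ kills the homology of $\Hom_\B(Q',Q)$.
\end{proof}

\begin{theorem}\label{model.thm}
Every smooth and proper DG algebra $A$ over $K$ has an admissible model.
\end{theorem}

\begin{proof}
By Proposition~\ref{proper.prop}, we may assume that $A=\B[1/p]$ with
$\B$ proper. The perfect bimodule $A \oplus A[1]$ is the generic fibre of
a perfect $\B^e$-module $Q_0$. Since $Q_0$ is compact, there is a map
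$Q_0 \to \B \oplus \B[1]$ that is invertible over $K$. Its cone $Q$ is
perfect over $\Oo$ and torsion. If we take $Q$ semifree, then some $p^a$
is $\Oo$-linearly homotopic to $0$ on $Q$. Let $\A=\Oo+p^a\B$. This is a
proper algebra. Over $\A^e$, the modules $\B$ and $\B^e$ are isogenous to
$\A$ and $\A^e$, and $Q$ is isogenous to $0$ by Lemma~\ref{scal.le}.
Therefore in the isogeny category, $\A$ lies in the thick subcategory
generated by $\A^e$, so that it is a retract of a perfect bimodule.
\end{proof}

\section{Connective covers.}\label{conn.sec}

\subsection{Estimates.}

Fix an admissible algebra $\A$. In this section, a {\em ring} is an
associative $\Oo$-algebra without $p$-torsion placed in degree $0$. A
complex $M$ is {\em almost $a$-connective} if a single power of $p$ kills
$H_i(M)$ for all $i<a$; we omit $a$ if $a=0$. We write $\langle M\rangle$
for the thick subcategory generated by $M$.

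\begin{lemma}\label{est.le}
There is an integer $\ell \geq 0$ such that for any ring $S$, the algebra
$\Lambda=\A \otimes S$ has the following properties.
\begin{enumerate}
\item If a $\Lambda$-module $M$ lies in $\langle S^{\oplus\kappa}\rangle$
  as an $S$-module, for some cardinal $\kappa$, then $M \in \langle
  \Lambda^{\oplus\kappa}\rangle$ in the isogeny category.
\item If a right module $M$ and a left module $M'$ are bounded below and
  almost $a$-connective, resp.\ almost $b$-connective, then $M
  \otimes_\Lambda M'$ is almost $(a+b-\ell)$-connective.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\ell$ so that up to isogeny, $\A$ is a retract of a finite
extension of the bimodules $\A^e[i]$, $|i| \leq \ell$. Then up to
isogeny, $M$ is a retract of a finite extension of the modules $M
\otimes_S \Lambda[i]$, and this gives (i). In the same way, $M
\otimes_\Lambda M'$ is built from $M \otimes_S M'[i]$. The $S$-module
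$\tau_{<a}M$ has finitely many homology groups, each killed by a power of
$p$, so it is isogenous to $0$. The same holds for $\tau_{<b}M'$. Thus $M
\otimes_S M'$ is isogenous to an $(a+b)$-connective complex.
\end{proof}

For a ring $S$ and an infinite cardinal $\kappa$, let
$\Gamma=\End_S(S^{\oplus\kappa})$. Let $S'$ be its quotient by the ideal
$S^{\oplus\kappa} \otimes_S \Hom_S(S^{\oplus\kappa},S)$ of matrices with
finitely many non-zero rows. Then $S'$ is again a ring, and we call it a
{\em suspension} of $S$. We have the standard localization sequence
\begin{equation}\label{susp}
\Perf(S) \to \Perf(\Gamma) \to \Perf(S'),
\end{equation}
whose middle term has an Eilenberg swindle. Since $\A$ is proper, we have
$\End_\Lambda(\Lambda^{\oplus\kappa})=\A \otimes \Gamma$, so that
$\Perf(\A \otimes \Gamma) \cong \langle\Lambda^{\oplus\kappa}\rangle
\subset \D(\Lambda)$.

\begin{defn}
Let $n,m \geq 0$. A perfect module $Y$ over $\Lambda=\A \otimes S$ is a
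{\em generator of type $(n,m)$} if $\Lambda \in \langle Y\rangle$ in the
isogeny category, and
\begin{itemize}
\item[(a)] $\End(Y)$ is almost $(-n)$-connective,
\item[(b)] $M \otimes_\Lambda M'$ is almost $(-m)$-connective whenever
  $M$ and $M'$ are bounded below, and $\Hom(Y,M)$ and $Y \otimes_\Lambda
  M'$ are almost connective.
\end{itemize}
\end{defn}

\subsection{The inductive step.}

\begin{prop}\label{step.prop}
If $\A \otimes S$ has a generator of type $(n,m)$, then for some
suspension $S'$ of $S$, the algebra $\A \otimes S'$ has a generator of
type $(n',0)$, where $n'=\max(n+m-1,0)$.
\end{prop}

\begin{proof}
Let $Y$ be a cofibrant generator of type $(n,m)$. Choose $e,r \geq 0$
such that $p^e$ kills $H_{<-n}(\End(Y))$, and $H_{<-r}(Y)=0$.

\smallskip\noindent{\em Step 1: orthogonality.} Call a DG module $Z$
{\em positive} if it has no $p$-torsion, $p^e$ kills $H_{<0}(\Hom(Y,Z))$,
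and $H_{<-r}(Z)=0$. For example, $Y[n]$ is positive. Call a DG module
{\em negative} if it is obtained from $0$ by attaching a well-ordered
sequence of cells of two kinds. A cell of the first kind is $\Lambda[i]$,
$i \leq -r$, attached along any closed map. A cell of the second kind is
$Y[i]$, $i \leq 0$, attached along $p^ex$, where $x$ is a closed map from
$Y[i-1]$. Negative modules are cofibrant and have no $p$-torsion. Both
classes are closed under direct sums. We claim that
\begin{equation}\label{orth}
p^eH_{<0}(\Hom(M,Z))=0 \quad \text{for $M$ negative and $Z$ positive.}
\end{equation}
Indeed, let $f:M \to Z$ be a closed map of negative degree. We construct
$h$ with $dh=p^ef$ one cell at a time. On a cell of the first kind, the
obstruction is a cycle in $Z$ of degree $<-r$, hence a boundary. On a
cell of the second kind, it is a cycle in $\Hom(Y,Z)$ of negative degree
and of the form $p^ez$, where $z=f|_{Y[i]} \pm h \circ x$. Since
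$\Hom(Y,Z)$ has no $p$-torsion, $z$ is itself a cycle, and then $p^ez$ is
a boundary.

\smallskip\noindent{\em Step 2: the new generator.} Given a negative
module $M$, attach a cell of the first kind for every cycle in $M$ of
degree $<-r$, and a cell of the second kind for every cycle $x \in
\Hom(Y,M)$ of negative degree. Repeat this countably many times. Since
$Y$ is compact, the result $M^+$ is positive. Both $M^+$ and $M^+/M$ are
negative.

Let $M_0=Y$ and $M_{s+1}=M_s^+/M_s$. The connecting maps compose to a map
$M_{n+1}[-n-1] \to Y$, whose cone is an extension of the modules
$M_s^+[-s]$, $0 \leq s \leq n$. This map is a class in
$H_{-1}(\Hom(M_{n+1},Y[n]))$, so it is killed by $p^e$ by \eqref{orth}.
Therefore in the isogeny category, $Y$ lies in $\langle H_0\rangle$,
where $H_0=M_0^+ \oplus \dots \oplus M_n^+$, and so does $\Lambda$.

The modules $Y$ and $\Lambda$ are perfect over $S$, and the cells are
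their non-positive shifts. Hence there is $c$ such that every map in
$\D(S)$ from a cell to an $S$-module placed in a degree $>c$ vanishes.
Extending a homotopy cell by cell, we see that the same holds for $H_0$.
Since $H_0$ is also bounded below, it is quasiisomorphic over $S$ to a
bounded complex of projective modules. Choose an infinite $\kappa$ that
bounds the numbers of their generators, and let $H=H_0^{\oplus\kappa}$.
By Lemma~\ref{est.le}~(i) and the previous paragraph, $\langle
H\rangle=\langle\Lambda^{\oplus\kappa}\rangle$ in the isogeny category.

Let $\Gamma$ and $S'$ correspond to $\kappa$, and let $\wt{\Lambda}=\A
\otimes \Gamma$, $\Lambda'=\A \otimes S'$. Since
$K_0(\wt{\Lambda}[1/p])=0$, the module $H$ is isogenous to an object
$\wt{Y}$ of $\langle\Lambda^{\oplus\kappa}\rangle=\Perf(\wt{\Lambda})$.
It generates this category up to isogeny, and the same then holds for its
image $Y' \in \Perf(\Lambda')$. As $H$ is both positive and negative,
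\eqref{orth} shows that the complexes
\begin{equation}\label{three}
\End(\wt{Y}), \qquad \Hom(Y,\wt{Y}), \qquad \Hom(\wt{Y},Y)[n]
\end{equation}
are almost connective.

\smallskip\noindent{\em Step 3: condition (a).} By \eqref{susp},
$\End(Y')$ is the cone of the map
$$
\wt{Y} \otimes_\Lambda \Hom_\Lambda(\wt{Y},\Lambda) \to \End(\wt{Y}).
$$
The $\Lambda$-modules $M=\wt{Y}$ and $M'=\Hom_\Lambda(\wt{Y},\Lambda)[n]$
are bounded below, and $Y \otimes_\Lambda M'=\Hom(\wt{Y},Y)[n]$. By
\eqref{three} and condition (b) for $Y$, the source of the map is almost
$(-n-m)$-connective. Hence the cone is almost $(-n')$-connective.

\smallskip\noindent{\em Step 4: condition (b).} Let $M$ and $M'$ be
$\Lambda'$-modules as in (b). Since $\wt{\Lambda} \to \Lambda'$ is a
localization, none of the three complexes in (b) changes if we replace
$\Lambda'$ and $Y'$ with $\wt{\Lambda}$ and $\wt{Y}$. So we work in
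$\D(\wt{\Lambda})$, where $\wt{Y}$ is compact. Let $Z_0=M$. Let $Z_{s+1}$
be the cone of a map from a sum of copies of $\wt{Y}[s]$ to $Z_s$ that is
surjective on $H_s(\Hom(\wt{Y},-))$. By induction and \eqref{three},
$Z_s$ is bounded below, and $\Hom(\wt{Y},Z_s)$ is almost $s$-connective.
Since $\wt{\Lambda} \in \langle\wt{Y}\rangle$ up to isogeny, $Z_s$ itself
is almost $(s-c')$-connective, with $c'$ independent of $s$. By
Lemma~\ref{est.le}~(ii), $Z_s \otimes_{\wt{\Lambda}} M'$ is almost
connective for $s \gg 0$. The fibre of the map $M \otimes_{\wt{\Lambda}}
M' \to Z_s \otimes_{\wt{\Lambda}} M'$ is a finite extension of sums of
the complexes $\wt{Y} \otimes_{\wt{\Lambda}} M'[j]$, $j \geq 0$, so it is
also almost connective. This proves (b) with $m=0$.
\end{proof}

\begin{theorem}\label{conn.thm}
For any admissible $\A$, there are an iterated suspension $S$ of $\Oo$, a
connective DG algebra $\R$ over $\Oo$, and an $\Oo$-linear functor
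$\Perf(\R) \to \Perf(\A \otimes S)$ that induces an equivalence on
generic fibres.
\end{theorem}

\begin{proof}
By Lemma~\ref{est.le}~(ii), the free $\A$-module is a generator of type
$(n,\ell)$ for some $n$. After applying Proposition~\ref{step.prop}
finitely many times, we get a generator $Y$ of type $(0,0)$. Take
$\R=\tau_{\geq 0}\End(Y)$.
\end{proof}

\section{Motives.}\label{mot.sec}

\subsection{Negligible motives.}

Let $\Mot$ be the presentable stable $\infty$-category of localizing
motives over $\Oo$, and let $U$ be the universal localizing invariant
that commutes with filtered colimits (\cite{ct}, \cite{bgt}, \cite{hss}).
The functor $U$ is symmetric monoidal. The unit $\one$ is compact and
corepresents non-connective $K$-theory $\K$. For a functor $F$ on $\Mot$,
we write $F(\A)$ for $F(U(\A))$.

\begin{defn}
A motive $M$ is {\em torsion} if $M \otimes U(K)=0$. It is {\em
negligible} if it lies in the thick subcategory generated by the motives
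$M' \otimes U(\Oo/p^n)$, $M' \in \Mot$, $n \geq 1$. An exact functor from
$\Mot$ to spectra is {\em generic} if it vanishes on negligible motives.
\end{defn}

Note that a lax symmetric monoidal exact functor $F$ is generic as soon
as the rings $F(\Oo/p^n)$ vanish.

\begin{lemma}\label{tors.le}
\begin{enumerate}
\item A torsion motive is a filtered colimit of negligible ones.
\item Let $M \to M'$ be a map with torsion cone. Then for any $x:\one \to
  M'$, there is a map $\eta:\one' \to \one$ with negligible cone such
  that $x \circ \eta$ lifts to $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=\End_\Oo(\Oo/p)$, so that $\Perf(T)$ is the kernel of $\Perf(\Oo)
\to \Perf(K)$. A torsion motive $M$ satisfies $M \cong M \otimes U(T)$.
Write $T$ as a filtered colimit of finite cell algebras $T_\alpha$ with
$T_\alpha[1/p]=0$. The diagonal bimodule of $T_\alpha$ is compact and
vanishes over $K$, so its endomorphism algebra has homology killed by a
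power of $p$. By Lemma~\ref{latt.le}~(iii), some $\Oo/p^n$ acts on this
bimodule. Thus the identity functor of $\Perf(T_\alpha)$ factors through
$\Perf(T_\alpha \otimes \Oo/p^n)$, and $U(T_\alpha)$ is negligible. This
gives (i). In (ii), the composition of $x$ with the map to the cone
factors through a negligible motive $Z$, by (i) and compactness of
$\one$. Let $\one'$ be the fibre of $\one \to Z$.
\end{proof}

\subsection{Duality.}

For a proper algebra $\A$, the tensor product of a right and a left
module gives a pairing $\ev:U(\A) \otimes U(\A^{op}) \to \one$.

\begin{prop}\label{dual.prop}
Let $\A$ be admissible. There are a map $\eta:\one' \to \one$ with
negligible cone and a map $c:\one' \to U(\A^{op}) \otimes U(\A)$ such that
$$
(\ev \otimes \id) \circ (\id \otimes c)=\id \otimes \eta, \qquad
(\id \otimes \ev) \circ (c \otimes \id)=\eta \otimes \id.
$$
Over $K$, the map $c$ is the class of the diagonal bimodule. Moreover,
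$\id \otimes \eta:U(\A) \otimes \one' \to U(\A)$ factors through
$U(\R)[-j]$ for some connective DG algebra $\R$ and some $j$.
\end{prop}

\begin{proof}
By \eqref{susp}, a $j$-fold suspension $S$ of $\Oo$ has motive $\one[j]$.
Therefore Theorem~\ref{conn.thm} gives a map $U(\R)[-j] \to U(\A)$ with
torsion cone. Let $\F=\langle \A^e \oplus \A\rangle \subset \D(\A^e)$.
Its objects are perfect on either side, so that $U(\F)$ acts on $U(\A)$
and on $U(\A^{op})$. The class $x:\one \to U(\F)$ of the diagonal acts by
the identity, and $U(\A^e)=U(\A^{op}) \otimes U(\A)$ acts by contraction
with $\ev$. Since $\A$ is admissible, $\Perf(\A^e) \to \F$ is an
equivalence over $K$. Thus the composition
$$
U(\A^{op}) \otimes U(\R)[-j] \to U(\A^{op}) \otimes U(\A) \to U(\F)
$$
has torsion cone. Apply Lemma~\ref{tors.le}~(ii) to this composition and
to $x$, and let $c$ be the image of the resulting lift.
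\end{proof}

Let $\Mot^{ad}$ be the full subcategory spanned by admissible algebras in
the Verdier quotient of $\Mot$ by the ideal of negligible motives.
Generic functors descend to $\Mot^{ad}$. We say that a generic lax
symmetric monoidal functor $F$ {\em satisfies the K\"unneth formula} if
$F(\A) \otimes_{F(\one)} F(\A') \cong F(\A \otimes \A')$ for admissible
$\A$ and $\A'$.

\begin{corr}\label{dual.corr}
Let $F$ and $F'$ be generic functors, and let $\A$ be admissible.
\begin{enumerate}
\item A map $F \to F'$ that is invertible on connective algebras is
  invertible on $\A$.
\item Assume that $F$ and $F'$ satisfy the K\"unneth formula. Then any
  multiplicative map $F \to F'$ of functors on $\Mot^{ad}$ induces an
  equivalence $F(\A) \otimes_{F(\one)} F'(\one) \cong F'(\A)$.
\end{enumerate}
\end{corr}

\begin{proof}
By Proposition~\ref{dual.prop}, in the Verdier quotient $U(\A)$ is a
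retract of $U(\R)[-j]$, and it is dual to $U(\A^{op})$. The first fact
gives (i). The second gives (ii), since a monoidal map between symmetric
monoidal functors is invertible on dualizable objects \cite[Proposition
4.6]{amn}.
\end{proof}

\subsection{Analytic $K$-theory.}

For $M \in \Mot$, let
$$
\Kan(M)=\LK\lim_n \K(M \otimes U(\Oo_C/p^n)), \qquad
TC(M)=TC(M \otimes U(\Oo_C);\Z_p).
$$
Note the base change to $\Oo_C$ implicit in the notation $TC(M)$. These
are lax symmetric monoidal functors with an action of $G$. By \cite{bcm},
we have $\LK\K(\Z/p^n)=0$ for all $n$. Therefore $\LK\K$, $\Kan$ and $\LK
TC$ are generic.

\begin{prop}\label{tc.prop}
For admissible $\A$, there is a natural multiplicative equivalence
$\Kan(\A) \cong \LK TC(\A)$.
\end{prop}

\begin{proof}
Both functors map to $\LK\lim_n TC(- \otimes U(\Oo_C/p^n);\Z_p)$, which
is generic for the same reason. By Corollary~\ref{dual.corr}~(i), it
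suffices to check that both maps are invertible on a connective algebra
$\R$. By the Dundas--Goodwillie--McCarthy theorem \cite{dgm}, the
$p$-completed fibre of the cyclotomic trace for $\R \otimes \Oo_C/p^n$
does not depend on $n$. For $n=1$ it is a module over $\K(\Z/p)$, so it
is $K(1)$-acyclic. This settles the first map. The second one is
invertible by the $p$-adic continuity of $TC$ for connective algebras
\cite[Section 5]{cmm}. (Modulo $p$, the tower $\R \otimes \Oo_C/p^n$ is
pro-isomorphic to $\R \otimes \Oo_C$, and so the same holds for every
skeleton of the cyclic bar construction.)
\end{proof}

\begin{prop}\label{func.prop}
Let $\A$ and $\A'$ be admissible, with generic fibres $A$ and $A'$. Then
any class $x \in K_0(A^{op} \otimes_K A')$ induces a map $\Kan(\A) \to
\Kan(\A')$, compatibly with composition of bimodules and with the action
of $G$. The diagonal bimodule induces the identity.
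\end{prop}

\begin{proof}
Modulo $p$, the functor $\LK\K$ commutes with filtered colimits. By
Lemma~\ref{tors.le}~(i), it therefore vanishes on torsion motives. We get
a natural multiplicative map
$$
\K(M \otimes U(K)) \to \LK\K(M \otimes U(K)) \cong \LK\K(M) \to \Kan(M).
$$
Apply it to $x$, with $M=U(\A^{op} \otimes \A')$, and contract the result
with $\ev$. Composition of bimodules is also given by contraction with
$\ev$, so it is respected. To compute the resulting map, we may lift $x$
to a map $\one' \to M$ by Lemma~\ref{tors.le}~(ii), and apply $\Kan$ to
the induced diagram
\begin{equation}\label{roof}
U(\A) \longleftarrow U(\A) \otimes \one' \longrightarrow U(\A').
\end{equation}
For the diagonal, take the lift $c$ of Proposition~\ref{dual.prop}.
\end{proof}

By Theorem~\ref{model.thm} and Proposition~\ref{func.prop}, we may set
$\Kan(A)=\Kan(\A)$ for any smooth and proper $A$ over $K$ and any
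admissible model $\A$.

\begin{remark}
Properness of the model would not be enough. The algebra
$T=\End_\Oo(\Oo/p)$ is proper and has zero generic fibre, but $\Kan(T)
\cong \Kan(\Oo) \neq 0$.
\end{remark}

\section{Periods.}\label{per.sec}

\subsection{Periodic and co-periodic theories.}

Let $X(M)=THH(M \otimes U(\Oo_C);\Z_p)$. This is a symmetric monoidal
functor from $\Mot$ to $p$-complete cyclotomic $X(\one)$-modules. Let
$N=X^{hS^1}$, and let $P$ be the $p$-completion of $(X^{tC_p})^{hS^1}$.
Following \cite{ns}, we take $TC$ to be the equalizer of the maps
$\phi,\can:N \to P$. If $X(M)$ is bounded below, then $P(M)$ is the
$p$-completion of $X(M)^{tS^1}$, and the fibre of $\can$ is bounded
below.

Let $\Ai=W(\Oo_C^\flat)$, $\varpi=[p^\flat]$, $\mu=[\varepsilon]-1$ and
$\xi=\mu/\phi^{-1}(\mu)$ have their usual meaning. By \cite[Section
6]{bms}, we have
$$
\pi_*N(\one)=\Ai[\sigma,t]/(\sigma t-\xi), \qquad
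\pi_*P(\one)=\Ai[t^{\pm 1}],
$$
with $\sigma$ of degree $2$ and $t$ of degree $-2$. The map $\can$
inverts $t$, the map $\phi$ is Frobenius-semilinear with
$\phi(\sigma)=t^{-1}$, and $N/t=X$. The ring $\ku=TC(\one)$ is $p$-adic
connective complex $K$-theory. Thus $\pi_*\ku=\Z_p[\beta]$, and on
$\ku$-modules, $\LK$ is $(-)[\beta^{-1}]^\wedge_p$. The image of $\beta$
in $\pi_2N(\one)$ is a unit multiple of $\phi^{-1}(\mu)\sigma$
(\cite{he}, \cite{hn}).

The {\em co-periodic} theory is obtained by inverting $\sigma$ instead of
$t$:
$$
\bP(M)=N(M)[\sigma^{-1}]^\wedge_{(p,\xi)}, \qquad \bA=\bP(\one), \qquad
\pi_*\bA=\Ai[\sigma^{\pm 1}].
$$
We have $\bP/\xi=X[\sigma^{-1}]^\wedge_p$. Therefore $\bP$ is a symmetric
monoidal functor from $\Mot$ to $(p,\xi)$-complete $\bA$-modules. As a
module over $N(\one)$ via $\phi$, the spectrum $P(M)$ is $(p,t)$-complete,
and $\sigma$ acts on it invertibly. Hence $\phi$ factors through a
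multiplicative map $\phi:\bP \to P$.

Let $\xi_s=\phi^s(\xi)$ for $s \geq 0$. This is a unit multiple of
$p-\varpi^{p^s}$. From now on, $d$ stands for $p$ or for one of the
$\xi_s$. Then $\Ai/d$ is a complete valuation ring of rank $1$ with
pseudo-uniformizer $\varpi$, and the ideals $(d,\varpi)$ and $(p,\xi)$
define the same topology. For a module $Z$ over $N(\one)$, we write
$$
Z_{(d)}=Z[\varpi^{-1}]^\wedge_d,
$$
where $P$ is a module via $\can$. The ring $\pi_0\bA_{(d)}$ is a complete
discrete valuation ring. It is $W(C^\flat)$ if $d=p$, and $\phi^s$
identifies it with $B_{dR}^+$ if $d=\xi_s$. The element $\beta$ is
invertible in $\bA_{(d)}$. Modulo $p$, each of $\beta$ and $\varpi$
divides a power of the other in $\pi_*N(\one)$, so that $Z_{(p)}=\LK Z$.
The group $G$ preserves $\sigma$, $\varpi$ and $d$ up to units, so all
these constructions are $G$-equivariant.

\begin{lemma}\label{gen.le}
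The functors $\bP_{(d)}$ are generic. For $d \neq \xi$, so are $N_{(d)}$
and $P_{(d)}$, and $\can:N_{(d)}(\A) \to P_{(d)}(\A)$ is an equivalence
for every admissible $\A$.
\end{lemma}

\begin{proof}
Let $d \neq \xi$. On a connective algebra, the fibre of $\can$ is bounded
below, so each of its homotopy groups is killed by a power of $\xi=\sigma
t$. Since $\xi$ is invertible in the field $\Ai[\varpi^{-1}]/d$, the map
$\can:N_{(d)} \to P_{(d)}$ is an equivalence on connective algebras. In
particular, on $\Oo/p^n$ we have ring maps
\begin{equation}\label{Phi}
\bP_{(d)} \xrightarrow{\phi} P_{(\phi(d))} \cong N_{(\phi(d))} \to
\bP_{(\phi(d))}
\end{equation}
for every $d$. Now $\bP_{(\xi)}(\Oo/p^n)=0$, because $\varpi$ acts on
$\bP/\xi$ as $p$, and $p^n=0$ in $THH(\Oo_C/p^n)$. By \eqref{Phi} and
induction, all three functors vanish on $\Oo/p^n$ for $d=\xi_s$, $s \geq
1$. For $d=p$, their values are algebras over $\LK TC(\Oo/p^n)=0$. The
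last claim follows from Corollary~\ref{dual.corr}~(i).
\end{proof}

Thus \eqref{Phi} defines a multiplicative map
$$
\Phi:\bP_{(d)} \to \bP_{(\phi(d))}
$$
of functors on $\Mot^{ad}$. It commutes with the natural maps from $TC$,
and it is an equivalence on $\one$.

\subsection{Finiteness.}

We will use two standard facts about modules $Z$ over a commutative ring
spectrum whose homotopy is even, such as $\bA$ or $\ku$.
\begin{itemize}
\item[(F1)] A non-zero-divisor $d$ acts by $0$ on the module $Z/d$. Thus
  $Z/d$ is a retract of $(Z/d)/d$.
\item[(F2)] If $\pi_*Z$ has finite projective dimension and is killed by
  an element $x$, then a power of $x$ acts by $0$ on the module $Z$ (the
  ghost lemma, \cite{chr}).
\end{itemize}
The hypothesis on projective dimension always holds over $\ku$. Over
$\bA$ it holds when $d$ kills $\pi_*Z$, since a valuation ring of rank
$1$ has global dimension at most $2$.

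Call an $\Ai/d$-module {\em small} if it has a finitely generated
submodule with quotient killed by a power of $\varpi$. The torsion of a
small module is killed by a power of $\varpi$. Hence if a map of small
modules becomes invertible after inverting $\varpi$, then its kernel and
cokernel are killed by a power of $\varpi$. For the rest of this section,
$\A$ is admissible, and $\eta$ and $c$ are as in
Proposition~\ref{dual.prop}.

\begin{prop}\label{fin.prop}
The groups $\pi_i(\bP(\A)/d)$ are small, $\bP_{(d)}(\A)$ is a perfect
$\bA_{(d)}$-module, and $\bP_{(d)}$ satisfies the K\"unneth formula. The
map $\Phi:\bP_{(d)}(\A) \to \bP_{(\phi(d))}(\A)$ is an equivalence.
\end{prop}

\begin{proof}
By Lemma~\ref{gen.le}, some power $\varpi^a \in \pi_0(\bA/d)$ lifts along
$\eta$ to a class $\gamma \in \pi_0(\bP(\one')/d)$. Write $Z/I$ for
$Z/(d,\varpi^{a+2})$. Since $\bP$ is symmetric monoidal, $c(\gamma)$
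gives a class in
$$
\pi_0\bigl(\bP(\A^{op}) \otimes_\bA \bP(\A)/I\bigr),
$$
where the tensor product is not completed. This class comes from
$\bP(\A^{op}) \otimes_\bA Q/I$ for some perfect $\bA$-module $Q$ mapping
to $\bP(\A)$. Contract it with $\ev$. By Proposition~\ref{dual.prop}, the
map $\varpi^a:\bP(\A) \to \bP(\A)/I$ factors through $Q/I$. By (F1), the
map $\varpi^a:\bP(\A)/d \to \bP(\A)/I$ then factors through $(Q/I)/d$.
The homotopy groups of the latter are finitely presented, since $\Ai/d$
is coherent.

Let $H=\pi_i(\bP(\A)/d)$. As $H/\varpi^{a+2}H$ embeds into
$\pi_i(\bP(\A)/I)$, we see that $\varpi^aH/\varpi^{a+2}H$ is a submodule
of a finitely generated module. Any such submodule $H'$ has a finitely
generated submodule containing $\varpi H'$. (This reduces by induction to
the fact that an ideal in $\Ai/d$ is principal up to an arbitrarily small
fractional power of $\varpi$.) Thus there is a finitely generated $H_0
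\subset H$ with $\varpi^{a+1}H \subset H_0+\varpi^{a+2}H$. The module
$\varpi^{a+1}(H/H_0)$ is then divisible by $\varpi$. It is also derived
$\varpi$-complete, so it vanishes, and $H$ is small.

It follows that the homotopy groups of $\bP_{(d)}(\A)$ are finitely
generated modulo $d$. Being derived $d$-complete, they are finitely
generated, and $\bP_{(d)}(\A)$ is perfect. Next, choose a finite sum $Q'$
of shifts of $\bA/d$ and a map $Q' \to \bP(\A)/d$ that is invertible
after inverting $\varpi$. By smallness and (F2), a power of $\varpi$ acts
by $0$ on its cone. This property survives both the ordinary and the
completed tensor product with $\bP(\A')$. Therefore the K\"unneth map for
$\bP_{(d)}$ is invertible modulo $d$, hence invertible. The last claim is
Corollary~\ref{dual.corr}~(ii).
\end{proof}

\subsection{The \'etale point.}

In what follows, we identify $\Kan(\A)$ with $\LK TC(\A)$ by
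Proposition~\ref{tc.prop}. Note that $\Kan(\one)=\ku[\beta^{-1}]$.

\begin{prop}\label{et.prop}
The groups $\Kan_i(\A)$ are finitely generated over $\Z_p$, the natural
map $\Kan(\A) \otimes_\ku \bA_{(p)} \to \bP_{(p)}(\A)$ is an equivalence,
and $\Kan$ satisfies the K\"unneth formula.
\end{prop}

\begin{proof}
By Lemma~\ref{gen.le}, $\LK TC(\A)$ is the fibre of the endomorphism
$\id-\can^{-1}\phi$ of $N_{(p)}(\A)$. The maps $\can^{-1}\phi$ and $\Phi$
are the two compositions of the same pair of maps between $N_{(p)}(\A)$
and $\bP_{(p)}(\A)$. Therefore $\LK TC(\A)$ is also the fibre of the
endomorphism $\id-\Phi$ of $\bP_{(p)}(\A)$. By
Proposition~\ref{fin.prop}, $D=\pi_i\bP_{(p)}(\A)$ is a finitely generated
$W(C^\flat)$-module, and $\Phi$ is a Frobenius-semilinear bijection of
$D$. Since $C^\flat$ is algebraically closed, Lang's theorem shows that
$\id-\Phi$ is surjective on $D$, and $D=D^\Phi \otimes_{\Z_p}
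W(C^\flat)$. This proves the first two claims. The K\"unneth formula
descends from $\bP_{(p)}$, since $\Z_p \to W(C^\flat)$ is faithfully
flat.
\end{proof}

\subsection{Overconvergence.}

There is no obvious map from $\Kan(\A)$ to $\bP_{(\xi_s)}(\A)$, because
the target is not $p$-complete. We construct one from the following
uniform bound.

\begin{lemma}\label{beta.le}
The $\beta$-power torsion in $\pi_*(TC(\A)/p)$ is killed by a single
power of $\beta$.
\end{lemma}

\begin{proof}
Some power $\beta^a$ lifts along $\eta$ to a class $\gamma \in
\pi_*(TC(\one')/p)$. By the K\"unneth formula of
Proposition~\ref{et.prop}, after increasing $a$, the class $c(\gamma)$
comes from $TC(\A^{op}) \otimes_\ku TC(\A)/p$. It then comes from
$TC(\A^{op}) \otimes_\ku Q/p$ for a perfect $\ku$-module $Q$ mapping to
$TC(\A)$. As in Proposition~\ref{fin.prop}, we conclude that the
endomorphism $\beta^a$ of $TC(\A)/p$ factors through a perfect
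$\ku$-module. The homotopy of such a module is finitely generated over
$\Z_p[\beta]$, so its $\beta$-power torsion is bounded.
\end{proof}

\begin{lemma}\label{spread.le}
Let $Z$ be a $(p,\xi)$-complete $\bA$-module such that $\varpi^a$ kills
$\pi_*(Z/p)$. Then $Z_{(\xi_s)}=0$ whenever $p^s>2a$.
\end{lemma}

\begin{proof}
Let $H=\pi_i(Z/\xi_s)$. The quotient $H/pH$ embeds into
$\pi_i(Z/(p,\xi_s))$, so it is killed by $\varpi^{2a}$. On $H$ we have
$p=\varpi^{p^s}$. Thus $\varpi^{2a}H$ is divisible by $\varpi$ and
derived $\varpi$-complete, so it vanishes.
\end{proof}

For $M \in \Mot$, consider the natural diagram
\begin{equation}\label{zigzag}
\tau_{\geq 0}\LK TC(M) \hotimes_\ku \bA \xleftarrow{\ \lambda\ }
\tau_{\geq 0}TC(M) \hotimes_\ku \bA \xrightarrow{\ \rho\ } \bP(M),
\end{equation}
where the tensor products are $(p,\xi)$-completed.

\begin{prop}\label{over.prop}
For $M=U(\A)$ and $s \gg 0$, the maps $\lambda_{(\xi_s)}$ and
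$\rho_{(\xi_s)}$ are equivalences. Together with $\Phi^{-s}$, they give a
$G$-equivariant equivalence
$$
\Kan(\A) \otimes_\ku \bA_{(\xi)} \cong \bP_{(\xi)}(\A).
$$
It does not depend on $s$, and it is compatible with products and with
the diagrams \eqref{roof}.
\end{prop}

\begin{proof}
Let $E_1=\tau_{\geq 0}TC(\A)$ and $E_2=\tau_{\geq 0}\LK TC(\A)$. By
Proposition~\ref{et.prop}, $E_2$ is a perfect $\ku$-module, and
$E_2[\beta^{-1}]=\Kan(\A)$. The map $\pi_*(E_1/p) \to \pi_*(E_2/p)$ is
invertible after inverting $\beta$. Its target is finitely generated, and
its source embeds into $\pi_*(TC(\A)/p)$. By Lemma~\ref{beta.le}, both
its kernel and its cokernel are killed by a power of $\beta$. By (F2), a
power of $\beta$ acts by $0$ on the cone of $E_1/p \to E_2/p$. Therefore
a power of $\varpi$ kills the homotopy of the cone of $\lambda/p$, and
the same is true before completion.

It follows that the homotopy groups of $(E_1 \hotimes_\ku \bA)/p$ are
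small, and that the completion makes no difference once $\varpi$ is
inverted. After inverting $\varpi$, the map $\rho/p$ is therefore the
reduction modulo $p$ of the equivalence of Proposition~\ref{et.prop}. Its
target has small homotopy groups by Proposition~\ref{fin.prop}. So a
power of $\varpi$ also kills the homotopy of the cone of $\rho/p$. Now
Lemma~\ref{spread.le} applies to both cones, and gives
$$
\Kan(\A) \otimes_\ku \bA_{(\xi_s)} = E_2 \otimes_\ku \bA_{(\xi_s)}
\cong \bP_{(\xi_s)}(\A)
$$
for $s \gg 0$. The maps $\Phi^s:\bA_{(\xi)} \to \bA_{(\xi_s)}$ and
$\Phi^s:\bP_{(\xi)}(\A) \to \bP_{(\xi_s)}(\A)$ are $\ku$-linear
equivalences by Proposition~\ref{fin.prop}. This gives the equivalence of
the statement.

The diagram \eqref{zigzag} is $G$-equivariant and lax symmetric monoidal.
It can equally be formed with $N$ or $P$ in place of $\bP$, compatibly
with $\phi$ and $\can$, since $TC$ is their equalizer. As $E_1$ and $E_2$
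are connective, the first argument in the proof of Lemma~\ref{gen.le}
applies to $E_j \hotimes_\ku \can$, $j=1,2$. Thus $\Phi$ acts on the whole
diagram, and the result does not depend on $s$.

Finally, $\LK TC(\Oo/p^n)=0$ means that a power of $\beta$ is divisible
by $p$ in the ring $\pi_*TC(\Oo/p^n)$. So for any negligible $Z$, a power
of $\beta$ kills $\pi_*(TC(Z)/p)$. Then Lemma~\ref{beta.le} also holds
for the middle term of \eqref{roof}, and $\lambda_{(\xi_s)}$ is invertible
on it for $s \gg 0$. Compatibility with \eqref{roof} now follows from the
naturality of \eqref{zigzag}.
\end{proof}

\subsection{The de Rham point.}

Let $HH(M)$ be the Hochschild homology over $K$ of the generic fibre of
$M$, and let $HC^-(M)=HH(M)^{hS^1}$. Then $\pi_*HC^-(\one)=K[u]$, with
$u$ of degree $-2$.

\begin{prop}\label{dr.prop}
There is a natural multiplicative $G$-equivariant equivalence
$$
HC^-(\A) \otimes_{HC^-(\one)} \bA_{(\xi)} \cong \bP_{(\xi)}(\A).
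$$
The map $K[u] \to B_{dR}^+[\sigma^{\pm 1}]$ is the standard embedding on
$K$, and it sends $u$ to a unit multiple of $\xi\sigma^{-1}$.
\end{prop}

\begin{proof}
The higher homotopy groups of $THH(\Oo;\Z_p)$ are torsion \cite{lm}, so
that $THH(\Oo;\Z_p)[1/p] \cong K$. Since $HH(M)=THH(M)
\otimes_{THH(\Oo)} K$, we get a multiplicative $S^1$-equivariant map
$HH(M) \to X(M)[1/p]$, invariant under $G$. It induces
$$
HC^-(M) \to (X(M)[1/p])^{hS^1} = N(M)[1/p]^\wedge_t \to \bP_{(\xi)}(M).
$$
The last map exists because its target is $t$-complete, with $p$
invertible. The functor $HC^-$ is generic. It satisfies the K\"unneth
formula, since $HH(\A)$ is finite-dimensional and hence a finite
extension of shifts of the trivial representation of $S^1$. By
Proposition~\ref{fin.prop}, Corollary~\ref{dual.corr}~(ii) applies and
gives the equivalence.

The map $K \to B_{dR}^+$ lands in $(B_{dR}^+)^G=K$ and reduces to the
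inclusion $K \subset C$, so it is the standard one. Both $u$ and
$t=\xi\sigma^{-1}$ generate the kernel of the map from
$\pi_*(X(\one)[1/p])^{hS^1}$ to $\pi_*X(\one)[1/p]$, so they differ by a
unit.
\end{proof}

\section{DG categories.}\label{dg.sec}

\subsection{Statements.}

A smooth and proper DG category is derived Morita equivalent to a DG
algebra, and DG functors between such categories correspond to perfect
bimodules. So we continue to speak of algebras. The Hodge filtration
$F^jHP_i(A)$ is the image of $u^j:HC^-_{i+2j}(A) \to HP_i(A)$.

\begin{theorem}\label{main.thm}
Let $A$ be any smooth and proper DG algebra over $K$.
\begin{enumerate}
\item The groups $\Kan_i(A)$ are finitely generated $\Z_p$-modules. For
  any smooth and proper $A'$, we have
$$
\Kan(A) \otimes_{\Kan(K)} \Kan(A') \cong \Kan(A \otimes_K A'),
$$
  and $\Kan(A^{op})$ is dual to $\Kan(A)$ over $\Kan(K) \cong
  KU^\wedge_p$.
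\item For every $i$, there is a $G$-equivariant isomorphism
$$
\Kan_i(A) \otimes_{\Z_p} B_{dR} \cong HP_i(A) \otimes_K B_{dR}
$$
  that identifies $\Kan_i(A) \otimes_{\Z_p} B_{dR}^+$ with $\sum_j
  F^jHP_i(A) \otimes_K \xi^{-j}B_{dR}^+$. It is compatible with products
  and with the action of perfect bimodules.
\item The space $V=\Kan_i(A)[1/p]$ is a de Rham representation of $G$,
  and $D_{dR}(V) \cong HP_i(A)$ as filtered vector spaces. In
  particular, $V$ is potentially semistable.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{cris.thm}
Let $\A$ be smooth and proper over $\Oo$, with generic fibre $A$ and
special fibre $\A_k$. Then there is an isomorphism
$$
\Kan_i(A) \otimes_{\Z_p} B_{cris} \cong TP_i(\A_k) \otimes_{W(k)} B_{cris}
$$
compatible with $G$ and with Frobenius. In particular, $\Kan_i(A)[1/p]$
is crystalline.
\end{theorem}

\begin{corr}\label{int.corr}
Let $A$ be a smooth and proper DG algebra over any field of
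characteristic $0$. Then the characteristic polynomial of a perfect
$A$-bimodule acting on $HP_i(A)$ lies in $\Z[T]$, for $i=0$ and for
$i=1$.
\end{corr}

By comparison, the Lefschetz formula of \cite{lu} and \cite{po} only
controls the ratio of these two polynomials.

\subsection{Proofs.}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
Choose an admissible model by Theorem~\ref{model.thm}. Part (i) is
Proposition~\ref{et.prop} together with Proposition~\ref{dual.prop}. The
maps $\Z_p \to B_{dR}^+$ and $K[u] \to B_{dR}^+[\sigma^{\pm 1}]$ are
flat. Therefore Proposition~\ref{over.prop} and Proposition~\ref{dr.prop}
give
\begin{equation}\label{plus}
\Kan_*(A) \otimes_{\Z_p} B_{dR}^+ \cong HC^-_*(A) \otimes_{K[u]}
B_{dR}^+[\sigma^{\pm 1}],
\end{equation}
with the required compatibilities. Inverting $\xi$, we get the
isomorphism of (ii). The left-hand side of \eqref{plus} has no
$\xi$-torsion, so both sides embed into their localizations. Since
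$\sigma^{-j}$ is a unit multiple of $u^j\xi^{-j}$, the image of the
right-hand side in degree $i$ is $\sum_jF^jHP_i(A) \otimes_K
\xi^{-j}B_{dR}^+$. This proves (ii).

Reducing modulo $\xi$, we embed $V$ equivariantly into a finite sum of
Tate twists of $C$, so that the action of $G$ on $V$ is continuous.
Taking $G$-invariants in (ii), we see that $V$ is de Rham, and we compute
$D_{dR}(V)$ with its filtration. De Rham representations are potentially
semistable by \cite{be}.
\end{proof}

\begin{remark}
By \eqref{plus}, $HC^-_*(A)$ has no $u$-torsion. This is Kaledin's
degeneration theorem \cite{ka-sp}. We have not used it, so it follows
from the comparison, just as it does for varieties.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{cris.thm}]
Smooth and proper algebras over $\Oo$ are dualizable in $\Mot$, so the
argument of Corollary~\ref{dual.corr}~(ii) applies to them for functors
that need not be generic. The object $X(\A)$ lies in the thick
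subcategory of $S^1$-equivariant $X(\one)$-modules generated by the unit
(\cite[Section 2]{ma1}, based on \cite[Theorem 2.15]{amn}). Hence $N(\A)
\to \bP(\A)$ is an isomorphism in high degrees. Also, $\bP$ and $P$
satisfy the K\"unneth formula on such algebras, so that $\phi:\bP(\A) \to
P(\A)$ is an equivalence.

We claim that $TC(\A) \to \Kan(\A)$ is an isomorphism in high degrees.
Let $N'$ and $P'$ be the fibres of the maps from $N(\A)/p$ and $P(\A)/p$
to their localizations at $\varpi$. The fibre of $TC(\A)/p \to
\Kan(\A)/p$ is the equalizer of $\phi,\can:N' \to P'$. In high degrees,
$\phi$ is bijective on homotopy, and so is the action of $\sigma$ on
$\pi_*N'$. Take a class $x=\sigma y \in \pi_iN'$, $i \gg 0$, killed by
$\varpi^a$ with $a \geq 1$. Modulo $p$, the element $\xi$ is a unit
multiple of $\varpi$. Therefore $\can(x)=\xi t^{-1}\can(y)$ is killed by
$\varpi^{a-1}$, and so is $\phi^{-1}\can(x)$. Thus $\phi^{-1}\can$ is
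locally nilpotent, and $\phi-\can$ is bijective in high degrees. Since
both spectra are $p$-complete, the claim follows. In particular,
$\Kan(\A)=TC(\A)[\beta^{-1}]$, with no completion.

Let $R=\Oo_C \otimes_\Oo k$. By \cite{amn}, $TP$ satisfies the K\"unneth
formula over $k$ when one factor is smooth and proper. We thus have a
multiplicative map
$$
\Kan(\A) \to TP(\A_k \otimes_k R)[1/p\beta] \cong
TP(\A_k) \otimes_{TP(k)} TP(R)[1/p\beta],
$$
and by duality, it becomes an equivalence after base change to
$TP(R)[1/p\beta]$. With $B=TP_0(R)[1/p\mu]$, this gives
\begin{equation}\label{B}
\Kan_i(A) \otimes_{\Z_p} B \cong TP_i(\A_k) \otimes_{W(k)} B.
\end{equation}
This isomorphism is $G$-equivariant. It also commutes with the Frobenius
$\phi \circ \can^{-1}$ of $TP[1/p]$, because this fixes the image of $TC$.

By \cite[Theorem 8.17]{bms}, $TP_0(R)$ is the Nygaard completion of
$A_{cris}(R)$. Frobenius sends the $j$-th Nygaard step into
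$p^jA_{cris}(R)$, so it maps the completion to $A_{cris}(R)$. Moreover, a
power of the Frobenius of $R$ factors through $\Oo_C/p$. We get a map $B
\to B_{cris}$ that extends some power $\phi^r$ of the Frobenius of $\Ai$
and commutes with $G$ and $\phi$. Base change \eqref{B} along this map.
The resulting twist by $\phi^r$ is removed by the Frobenius of
$TP_i(\A_k)[1/p]$, which is bijective by the same duality argument.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{int.corr}]
The algebra and the bimodule are defined over a finitely generated field
$K'$ \cite{to}. Let $a \in K'$ be a coefficient of the polynomial. For
any prime $p$, any embedding $K' \to \overline{\Q}_p$ lands in a finite
extension $K$ of $\Q_p$. By Theorem~\ref{main.thm}, it sends our
polynomial to the characteristic polynomial of an endomorphism of a
$\Z_p$-lattice. So it sends $a$ into $\Z_p$. If $a$ were transcendental,
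we could choose an embedding with $|a|>1$. Hence $a$ is algebraic. Every
embedding $\Q(a) \to \overline{\Q}_p$ extends to $K'$. Therefore $a$ is
an algebraic integer, and every prime splits completely in $\Q(a)$. Thus
$a \in \Z$.
\end{proof}

\subsection{Comparison with algebraic $K$-theory.}\label{alg.subs}

Let $A_C=A \otimes_K C$. Since $\LK\K$ vanishes on torsion motives, we
have $\LK\K(A_C) \cong \LK\K(\A \otimes \Oo_C)$. This gives a
multiplicative $G$-equivariant map
\begin{equation}\label{alg}
\LK\K(A_C) \to \Kan(A),
\end{equation}
which is an equivalence for $A=K$.

Assume that on all tensor products of copies of $A$ and $A^{op}$, the
source of \eqref{alg} is perfect and satisfies the K\"unneth formula.
Then \eqref{alg} is an equivalence, by Theorem~\ref{main.thm}~(i) and the
argument of Corollary~\ref{dual.corr}~(ii). By Thomason's theorem
\cite{th1}, the assumption holds if $\Perf(A)$ is a semiorthogonal
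component of the derived category of a smooth proper variety. For such a
variety, $\Kan$ is therefore $p$-adic \'etale $K$-theory.

Conversely, if \eqref{alg} is an equivalence for all $A$, then its source
satisfies the K\"unneth formula by Theorem~\ref{main.thm}. So for
algebras defined over $K$, the K\"unneth conjecture of \cite{ma1} amounts
to the statement that \eqref{alg} is invertible, and this would transfer
both of our comparison theorems to algebraic $K$-theory. It is an
algebraization problem for classes given modulo every power of $p$, and
we leave it open.

\begin{thebibliography}{BMS}
\small

\bibitem[AMN]{amn} B. Antieau, A. Mathew, and T. Nikolaus, {\em On the
Blumberg--Mandell K\"unneth theorem for TP}, Selecta Math. 24 (2018).

\bibitem[Be]{be} L. Berger, {\em Repr\'esentations $p$-adiques et
\'equations diff\'erentielles}, Invent. Math. 148 (2002).

\bibitem[BCM]{bcm} B. Bhatt, D. Clausen, and A. Mathew, {\em Remarks on
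$K(1)$-local $K$-theory}, Selecta Math. 26 (2020).

\bibitem[BMS]{bms} B. Bhatt, M. Morrow, and P. Scholze, {\em Topological
Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math.
IH\'ES 129 (2019).

\bibitem[Bl]{bl} A. Blanc, {\em Topological K-theory of complex
noncommutative spaces}, Compos. Math. 152 (2016).

\bibitem[BGT]{bgt} A. Blumberg, D. Gepner, and G. Tabuada, {\em A
universal characterization of higher algebraic $K$-theory}, Geom. Topol.
17 (2013).

\bibitem[Ch]{chr} J.D. Christensen, {\em Ideals in triangulated
categories: phantoms, ghosts and skeleta}, Adv. Math. 136 (1998).

\bibitem[CT]{ct} D.-C. Cisinski and G. Tabuada, {\em Symmetric monoidal
structure on non-commutative motives}, arXiv:1001.0228.

\bibitem[CMM]{cmm} D. Clausen, A. Mathew, and M. Morrow, {\em $K$-theory
and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc.
34 (2021).

\bibitem[DGM]{dgm} B. Dundas, T. Goodwillie, and R. McCarthy, {\em The
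local structure of algebraic K-theory}, Springer, 2013.

\bibitem[E]{ef} A. Efimov, {\em Rigidity of the category of localizing
motives}, preprint, 2025.

\bibitem[H]{he} L. Hesselholt, {\em On the topological cyclic homology of
the algebraic closure of a local field}, Contemp. Math. 399 (2006).

\bibitem[HN]{hn} L. Hesselholt and T. Nikolaus, {\em Topological cyclic
homology}, in Handbook of Homotopy Theory, CRC Press, 2020.

\bibitem[HSS]{hss} M. Hoyois, S. Scherotzke, and N. Sibilla, {\em Higher
traces, noncommutative motives, and the categorified Chern character},
Adv. Math. 309 (2017).

\bibitem[K1]{ka-icm} D. Kaledin, {\em Motivic structures in
non-commutative geometry}, arXiv:1003.3210.

\bibitem[K2]{ka-co} D. Kaledin, {\em Co-periodic cyclic homology},
arXiv:1509.08784.

\bibitem[K3]{ka-sp} D. Kaledin, {\em Spectral sequences for cyclic
homology}, arXiv:1601.00637.

\bibitem[K4]{ka-tr} D. Kaledin, {\em Trace theories, B\"okstedt
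periodicity and Bott periodicity}, arXiv:2004.04279.

\bibitem[KKP]{kkp} L. Katzarkov, M. Kontsevich, and T. Pantev, {\em Hodge
theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. 78 (2008).

\bibitem[KST]{kst} M. Kerz, S. Saito, and G. Tamme, {\em K-theory of
non-archimedean rings I}, Doc. Math. 24 (2019).

\bibitem[LS]{ls} I. Levy and V. Sosnilo, {\em $c$-structures and trace
methods beyond connective rings}, arXiv:2509.14774.

\bibitem[LM]{lm} A. Lindenstrauss and I. Madsen, {\em Topological
Hochschild homology of number rings}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem[Lu]{lu} V. Lunts, {\em Lefschetz fixed point theorems for
Fourier--Mukai functors and DG algebras}, J. Algebra 356 (2012).

\bibitem[Mao]{mao} Z. Mao, {\em Equivariant aspects of de-completing
cyclic homology}, arXiv:2410.05994.

\bibitem[M1]{ma1} K. Matsumoto, {\em Towards the $p$-adic Hodge theory
for non-commutative algebraic varieties}, arXiv:2305.00292.

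\bibitem[M2]{ma2} K. Matsumoto, {\em Crystalline representations and
$p$-adic Hodge theory for non-commutative algebraic varieties}, preprint,
2023.

\bibitem[MW]{mw} S. Meyer and F. Wagner, {\em $q$-Hodge complexes and
refined $TC^-$}, preprint, 2024.

\bibitem[NS]{ns} T. Nikolaus and P. Scholze, {\em On topological cyclic
homology}, Acta Math. 221 (2018).

\bibitem[N]{ni} W. Nizio\l, {\em Crystalline conjecture via $K$-theory},
Ann. Sci. \'ENS 31 (1998).

\bibitem[PV]{pv} A. Petrov and V. Vologodsky, {\em On the periodic
topological cyclic homology of DG categories in characteristic $p$},
arXiv:1912.03246.

\bibitem[P]{po} A. Polishchuk, {\em Lefschetz type formulas for
dg-categories}, arXiv:1111.0728.

\bibitem[S]{sch} P. Scholze, {\em $p$-adic Hodge theory for
rigid-analytic varieties}, Forum Math. Pi 1 (2013).

\bibitem[T1]{th1} R. Thomason, {\em Algebraic $K$-theory and \'etale
cohomology}, Ann. Sci. \'ENS 18 (1985).

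\bibitem[T2]{th2} R. Thomason, {\em The classification of triangulated
subcategories}, Compos. Math. 105 (1997).

\bibitem[To]{to} B. To\"en, {\em Anneaux de d\'efinition des
dg-alg\`ebres propres et lisses}, Bull. London Math. Soc. 40 (2008).

\bibitem[TV]{tv} B. To\"en and M. Vaqui\'e, {\em Moduli of objects in
dg-categories}, Ann. Sci. \'ENS 40 (2007).

\end{thebibliography}

\end{document}
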